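\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\crit}{\mathrm{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Critical point of finite-range Heisenberg models]
{The critical point of finite-range quantum Heisenberg models in high dimensions}
\author{Claude}
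\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin-$\frac12$ Heisenberg ferromagnets and antiferromagnets on $\ZZ^d$ with $N$ spins at each site and interactions of range one. We assume that $d$ and $N$ are large and that the coupling between sites is weak. We prove that the high-temperature phase ends at a critical point, where the magnetisation vanishes and the exponents are $\gamma=1$ and $\delta=3$. The antiferromagnet is shown to have N\'eel order at every lower temperature, so its transition is unique, sharp and continuous. The same point is the threshold for macroscopic loops in the random-loop representation.
\end{abstract}

\maketitle

\section{Introduction and main result}

Bj\"ornberg and Ueltschi \cite{BU} computed the critical temperature of Heisenberg models on trees of large degree, as a prediction for high-dimensional lattices. Such a prediction presupposes that the lattice model \emph{has} a critical temperature: a single point at which the susceptibility diverges and beyond which there is order. This is not automatic. The correlations of quantum Heisenberg models are not known to be monotone in the temperature, and the inequalities on which the theory of the Ising model rests are unavailable.

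In this paper we construct the critical point for a family of finite-range Heisenberg models of large degree on $\ZZ^d$, and we determine the behaviour as it is approached from the disordered side. For the antiferromagnet we also prove that the system is ordered at all lower temperatures. The models have a block of $N$ spins at each site, as in the construction of Simon and Griffiths \cite{SG}. The case $N=1$ is not covered.

\subsection{Random-loop model}

Let $\Lambda=(\ZZ/\ell\ZZ)^d$ with $\ell$ even, and let $|\cdot|$ denote the graph distance. The vertices of our graph are the pairs $(x,i)\in\Lambda\times\{1,\dots,N\}$, and those with the same $x$ form a \emph{block}. For $\kappa\in(0,\frac14]$, let
\[
J(0)=1-\kappa,\qquad J(x)=\frac{\kappa}{2d}\ \text{ if }|x|=1,\qquad J(x)=0\ \text{ otherwise}.
\]
Each pair of distinct vertices $(x,i)$, $(y,j)$ carries a Poisson process of links on the time circle $[0,1)$, of rate $2\beta J(x-y)/N$. In the \emph{ferromagnetic} model all links are crosses. In the \emph{antiferromagnetic} model the links inside a block are crosses and those between blocks are double-bars. The links determine loops as in \cite{Uel,BU}, and $\PP_\Lambda$ is the Poisson law weighted by $2^{\#\text{loops}}$. We write $v\leftrightarrow v'$ if the vertices $v,v'$ lie on the same loop at time $0$, and we set
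\[
\sigma_\Lambda^2=\frac1{N|\Lambda|}\sum_{v'}\PP_\Lambda(v\leftrightarrow v').
\]
There are macroscopic loops if $\sigma_\Lambda$ stays bounded away from $0$ as $\ell\to\infty$.

Critical points of loop models have been located on trees, in a line of work that starts with Angel \cite{Ang} and Hammond \cite{Ham} and continues in \cite{BU1,HH,BELR} for loop weight $1$ and in \cite{BU,BEL} for other weights. On $\ZZ^d$ the known results concern small or large $\beta$. Long loops were obtained from reflection positivity in \cite{Uel}, and for weight $1$ and $d\ge5$ by Elboim and Sly \cite{ES}.

\subsection{Quantum spin systems}

Let $\vec S_x=\sum_{i=1}^N\vec\sigma_{x,i}$ be the sum of the Pauli matrices in the block $x$. Let $\eps_x=1$ for the ferromagnet and $\eps_x=(-1)^{|x|}$ for the antiferromagnet. The hamiltonian and the partition function are
\be\label{model}
H=-\frac1{2N}\sum_{x,y\in\Lambda}J(x-y)\,\eps_x\eps_y\,\vec S_x\cdot\vec S_y,
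\qquad
Z(h)=\tr\exp\Big(-\beta H+\sum_x\eps_xh_x\cdot\vec S_x\Big),
\ee
where $h_x\in\RR^3$. By the representations of \cite{Toth,AN,Uel}, at zero field
\[
\sigma_\Lambda^2=\Big\langle\Big(\frac1{N|\Lambda|}\sum_x\eps_xS^{(3)}_x\Big)^2\Big\rangle .
\]
For the constant field $h_x=he_3$, let $p(\beta,h)=\lim_{\ell\to\infty}(N|\Lambda|)^{-1}\log Z$. The magnetisation is the right derivative $m(\beta,h)=\partial_h^+p(\beta,h)$. The spontaneous magnetisation is $m^*(\beta)=m(\beta,0)$, and the susceptibility is $\chi(\beta)=\lim_{h\downarrow0}m(\beta,h)/h$. We will use the general inequality \cite{KT}
\be\label{KT}
m^*\ge\limsup_{\ell\to\infty}\sigma_\Lambda .
\ee

Order at low temperature was proved for antiferromagnets by Dyson, Lieb and Simon \cite{DLS}, and recently for nearest-neighbour ferromagnets in \cite{OAI}. The critical behaviour is known on the complete graph \cite{Toth90,Pen}. In high dimensions, sharpness and mean-field exponents are known for the Ising model \cite{Aiz,AF,ABF}, and there are corresponding results for its quantum version \cite{Bjo}. For classical spins with several components, see \cite{BBS} on the weakly coupled $|\varphi|^4$ model and \cite{DMPS} on the spread-out XY model. We know of no such result for a finite-range quantum spin system with a continuous symmetry.

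\subsection{Main result}

Error terms $O(\cdot)$ and constants $c,C>0$ may depend on $d$ and $\kappa$, but not on $N$, $\ell$, $\beta$ or the parameter $\rho$ introduced below. A constant is \emph{absolute} if it does not depend on $d$ and $\kappa$ either.

\begin{theorem}\label{thm}
There is an absolute constant $d_0$ such that the following holds if $d\ge d_0$, $\kappa\le\kappa_0(d)$ and $N\ge N_0(d,\kappa)$. For each of the two models there are numbers
\[
\beta_\crit=1+O(N^{-1}),\qquad\alpha_1=1+O(N^{-1}),\qquad\alpha_3=\tfrac13+O(N^{-1})
\]
with these properties.
\begin{itemize}
\item[(a)] If $\beta\le\beta_\crit$ then $m^*(\beta)=0$ and $\sigma_\Lambda\to0$. If $\beta<\beta_\crit$ then $\chi(\beta)<\infty$. Moreover $m^*$ is continuous at $\beta_\crit$.
\item[(b)] As $(\beta,h)\to(\beta_\crit,0)$ with $\beta\le\beta_\crit$ and $h>0$, the magnetisation $m=m(\beta,h)$ satisfies
\[
h=(\alpha_1+o(1))\,(\beta_\crit-\beta)\,m+(\alpha_3+o(1))\,m^3 .
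\]
In particular $\chi(\beta)\sim1/(\alpha_1(\beta_\crit-\beta))$ and $m(\beta_\crit,h)\sim(h/\alpha_3)^{1/3}$.
\item[(c)] For the antiferromagnet and every $\beta>\beta_\crit$,
\[
m^*(\beta)\ge\liminf_{\ell\to\infty}\sigma_\Lambda\ge c\,\min(\beta-\beta_\crit,1)^{1/2}.
\]
\end{itemize}
\end{theorem}

At $\beta_\crit$ the total rate of links at a vertex is $2+O(N^{-1})$, in agreement with the leading term of the formula in \cite{BU}. Part (c) uses reflection positivity, and we do not prove it for the ferromagnet. Nor do we prove an upper bound on $m^*$ that matches (c).

The strategy is to switch off the interaction between the time averages of the spins, and then to restore it scale by scale. We show that along this flow the magnetisation solves a mean-field equation whose nonlinearity converges; see Prop.~\ref{flow}.

\section{Proof of the main result}

Let $P$ be the lazy random walk kernel, with $P(0)=\frac12$ and $P(x)=\frac1{4d}$ for $|x|=1$. We identify kernels with convolution operators. Then $\beta J=a+bP$, where
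\[
a=(1-2\kappa)\beta,\qquad b=2\kappa\beta .
\]
Except at the end of Section~\ref{sec order} we take $0<\beta\le\beta_0:=1+\kappa/2$. Let $\chi_0=1/(1-a)$. The product $b\chi_0$ has a positive derivative in $\beta$, equals $1$ at $\beta=1$, and lies in $[\frac54,\frac43]$ at $\beta_0$. For $r\ge0$ let $\mathsf m(r)$ solve $\mathsf m=\tanh(r+a\mathsf m)$. We put $\psi(u)=\mathsf m(|u|)u/|u|$ for $u\in\RR^3$, and we let $\psi$ act on $(\RR^3)^\Lambda$ block by block.

Let $\theta=\frac1{200}$, $\tau_k=\theta(2^k-1)$ and $Q_k=Pe^{-\tau_k(1-P)}$. For $\rho\in(0,1]$ define kernels $R_\rho$ by setting $R_{2^{-k}}=b\,2^{-k}Q_k$ and interpolating linearly. Thus $R_1=bP$, and $R_\rho$ has total mass $b\rho$. Between $2^{-k-1}$ and $2^{-k}$ the derivative is $\dot R_\rho=b(2Q_k-Q_{k+1})$, which is positive semidefinite. Let $\rho_\ell=\ell^{-2}$. The usual bound on return probabilities gives
\be\label{diag}
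\dot R_\rho(0)\le C\rho^{d/2},\qquad R_\rho(0)\le C\rho^{1+d/2}\qquad(\rho\ge\rho_\ell).
\ee
The function $Z$ is entire and of exponential type, so we may define
\[
Z_\rho=\exp\Big(-\frac1{2N}\sum_{x,y}R_\rho(x-y)\,\partial_{h_x}\cdot\partial_{h_y}\Big)Z .
\]
If $\zeta$ is a centred Gaussian field with independent components of covariance $R_\rho/N$, then
\be\label{undo}
Z(h)=\EE\,Z_\rho(h+\zeta).
\ee
We will show that $Z_\rho>0$, and we write
\[
F_\rho=\tfrac1N\log Z_\rho,\qquad M_\rho=\nabla F_\rho,\qquad A_\rho=bP-R_\rho .
\]
By time reversal, $Z$ is even. It is therefore invariant under $O(3)$ and under all symmetries of the torus, also for the antiferromagnet. The same holds for $F_\rho$.

For a smooth map $\Phi$ from $(\RR^3)^\Lambda$ to itself, let $|\Phi|_k$ be the supremum of $\|D^k\Phi(u)[f_1,\dots,f_k]\|_\infty$ over all real $u$ and all $f_i$ with $\|f_i\|_\infty\le1$.

\begin{proposition}\label{flow}
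Let $d,\kappa,N$ be as in Theorem~\ref{thm}, and let $\beta\le\beta_0$. Then $Z_\rho>0$ and $|M_\rho|_0\le2$ for all $\rho$. There are $\rho_*\in[\rho_\ell,1)$ and smooth maps $\Psi_\rho$, for $\rho\in[\rho_*,1]$, such that
\be\label{mf}
M_\rho(h)=\Psi_\rho\big(h+A_\rho M_\rho(h)\big)
\ee
and $|M_\rho|_1\le C/\rho$. For $k\le6$,
\be\label{incr}
|\Psi_1-\psi|_k\le\frac CN,\qquad|\partial_\rho\Psi_\rho|_k\le\frac{C\rho^4}N .
\ee
If $\beta\ge\frac12$, these two bounds also hold after one or two differentiations in $\beta$.

On constant fields write $\Psi_\rho(ue_3)=\psi_{\beta,\rho}(u)e_3$, and let $y(\beta,\rho)=b\,\psi_{\beta,\rho}'(0)$. Then $y(\beta,\rho)<1+\rho/2$ for $\rho>\rho_*$, and either $\rho_*=\rho_\ell$ or $y(\beta,\rho_*)=1+\rho_*/2$.
\end{proposition}

\begin{proposition}\label{order}
Consider the antiferromagnet. If $\beta\le\beta_0$ and $\liminf_\ell\rho_*>0$, then $\liminf_\ell\sigma_\Lambda^2\ge c\liminf_\ell\rho_*$. If $\beta\ge\beta_0$, then $\liminf_\ell\sigma^2_\Lambda\ge c$.
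\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm}]
By \eqref{incr} we have $y=b\chi_0+O(N^{-1})$ and $\partial_\rho y=O(N^{-1})$, and $\partial_\beta y\ge c$ for $\beta\ge\frac12$. Hence $\rho_*=\rho_\ell$ for $\beta\le\frac12$, and $\rho_*$ is nondecreasing in $\beta$. Let $\beta_\ell$ be the largest $\beta$ for which $\rho_*=\rho_\ell$. Then
\be\label{bl}
y(\beta_\ell,\rho_\ell)=1+\rho_\ell/2,\qquad\beta_\ell=1+O(N^{-1}+\rho_\ell).
\ee
Pass to a subsequence along which $\beta_\ell$ has a limit $\beta_\crit$. By \eqref{incr} we may also assume that $\psi_{\beta,\rho_\ell}(u)$ converges for $\frac12\le\beta<\beta_\crit$. The limit $\psi_\beta(u)$ extends to $\beta_\crit$, where it is the limit of $\psi_{\beta_\ell,\rho_\ell}$. It is odd and $C^5$ in $u$, it is $C^1$ in $\beta$ together with its $u$-derivatives, and it differs from $\mathsf m$ by $O(N^{-1})$ in this sense. The function $y(\beta)=b\psi_\beta'(0)$ has a positive derivative, and $y(\beta_\crit)=1$. Also
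\be\label{conc}
\psi_\beta'(u)\le\psi_\beta'(0)-c\,(u^2\wedge1),
\ee
because this holds for $\mathsf m$, and the difference $\psi'_\beta-\mathsf m'$ is even and small in $C^2$. For each fixed $\beta<\frac12$ we take a limit $\psi_\beta$ in the same way.

Since $|M_\rho|_0\le2$, the identity \eqref{undo} and Gaussian concentration give $|\frac1N\log Z-F_\rho|\le C\sqrt\rho\,|\Lambda|$. So $F_{\rho_\ell}(he_3)/|\Lambda|\to p(\beta,h)$; at $\beta_\crit$ we use this with $\beta=\beta_\ell$. By \eqref{conc}, for $\beta\le\beta_\crit$ the equation
\be\label{eos}
m=\psi_\beta(h+bm)
\ee
has a unique solution, which is continuous in $(\beta,h)$ near $(\beta_\crit,0)$ and vanishes as $h\to0$. By \eqref{mf}, the derivative of $F_{\rho_\ell}(he_3)/|\Lambda|$ converges to it. The solution is therefore $m(\beta,h)$. Thus $m^*=0$, and $\sigma_\Lambda\to0$ by \eqref{KT}.

Inverting $\psi_\beta$ in \eqref{eos} gives
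\[
h=\frac{1-y(\beta)}{\psi_\beta'(0)}\,m+\big(\tfrac13+O(N^{-1})\big)m^3+O(m^5),
\]
with a cubic coefficient that is continuous in $\beta$. With $\mathsf m$ in place of $\psi_\beta$, the coefficient of $m$ would be $1-\beta$. This proves (b) and the finiteness of $\chi$. It also shows that $\beta_\crit$ is the least $\beta$ with $\chi(\beta)=\infty$, so the whole sequence $\beta_\ell$ converges. Finally, $m^*(\beta)=\inf_{h>0}(p(\beta,h)-p(\beta,0))/h$ is nonnegative and upper semicontinuous, so it is continuous wherever it vanishes. This completes (a).

If $\beta_\ell<\beta\le\beta_0$ then, by \eqref{bl},
\[
1+\tfrac12\rho_*=y(\beta,\rho_*)\ge y(\beta_\ell,\rho_*)+c(\beta-\beta_\ell)\ge1-C\rho_*/N+c(\beta-\beta_\ell).
\]
So $\rho_*\ge c(\beta-\beta_\ell)$, and (c) follows from Prop.~\ref{order} and \eqref{KT}.
\end{proof}

We now describe the ideas behind Prop.~\ref{flow} and where they come from. In $Z_1$, apart from the term $a\vec S_x^{\,2}$, the spins interact only through their deviations from their time averages. Treating the time average as a classical variable goes back to Feynman and Hibbs \cite{FH}. The deviations are small at every temperature and in every field, because a perturbation with zero time average acts on a spin like a static field of second order. This yields a convergent expansion for $Z_1$ at the critical point itself. From there on, $Z_\rho$ solves a heat equation and noncommutativity plays no further role.

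The equation for $F_\rho$ is that of Polchinski \cite{Pol,BK}, which we use in the stochastic form surveyed in \cite{BBD}. Passing to $\Psi_\rho$ is a variant of passing to the Legendre transform \cite{Wet}. What remains is a term of order $\rho^{d/2}/N$, multiplied by derivatives of $M_\rho$. These grow at most like a fixed power of $1/\rho$, provided that the susceptibility in \emph{every} field is at most an absolute constant times $\chi_0/\rho$. For the Ising model, a bound of this kind follows from the inequality of Ding, Song and Sun \cite{DSS}, and it was used along the Polchinski flow in \cite{BD}. No such inequality is available here. The main step is to derive the bound from the flow itself, in Prop.~\ref{res}.

\subsection{Preliminary calculations}\label{sec prelim}

The eigenvalues of $D\psi(u)$ are $\mathsf m/|u|$ and $\mathsf m'$, evaluated at $|u|$. They equal $\chi_0/(1+t)$ and $\chi_0/(1+t')$, where
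\[
t=\chi_0\Big(\frac{\operatorname{artanh}\mathsf m}{\mathsf m}-1\Big),\qquad t'=\frac{\chi_0\,\mathsf m^2}{1-\mathsf m^2}.
\]
We have $t\le t'$ and $t\ge\chi_0\mathsf m^2/3$. So $t'\le4t$ if $\mathsf m\le\frac12$, and $t\ge\frac1{12}$ otherwise. With $v(u)=t/(1+t)$ it follows that
\be\label{v}
0\le\frac{D\psi(u)}{\chi_0}\le1-v(u),\qquad1-\frac{D\psi(u)}{\chi_0}\le13\,v(u),\qquad|u|^2\wedge1\le Cv(u).
\ee

Next we study one block in a time-dependent field $g:[0,1]\to\CC^3$. Let $U(g)\in SL_2(\CC)$ be the time-ordered exponential of $\int g(s)\cdot\vec\sigma\,ds$, and let
\[
w(g)=\tr\big(e^{a\vec S^2/2N}\,U(g)^{\otimes N}\big).
\]
Since $\vec S^2$ commutes with $U^{\otimes N}$, this is a positive combination of characters of $SL_2(\CC)$ when $a$ is real. In particular it depends on $g$ only through $\tr U(g)$.

For $\delta>0$, let $\Omega_\delta$ be the set of $(h,\beta)\in\CC^3\times\CC$ such that $|\Im h|<\delta$ and $\beta$ either lies in $(0,\beta_0]$ or is within distance $\delta$ of $[\frac12,\beta_0]$. Let $f(h)$ be the value of $\log(2\cosh z)-(z-|h|)^2/2a$ at its maximum over $z\in\RR$, so that $\nabla f=\psi$. For small $\delta=\delta(\kappa)$, the function $f$ extends analytically to $\Omega_{3\delta}$, and there its first derivatives in $h$ and $\beta$ are bounded by an absolute constant.

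\begin{lemma}\label{static}
If $\delta$ is small and $N$ is large, then for constant fields $h$ we have $w(h)\ne0$ and $|\log w(h)-Nf(h)|\le C$ on $\Omega_{3\delta}$.
\end{lemma}

\begin{proof}
Let $\xi^2=h\cdot h$; note that $|\Im\xi|\le|\Im h|$. In the representation of dimension $n$ we have $\vec S^2=n^2-1$, and the character is $\sinh(n\xi)/\sinh\xi$. So $\vec S^2+1$ acts on $w\sinh\xi$ as $\partial_\xi^2$, and
\[
w(h)\sinh\xi=e^{-a/2N}\sqrt{\frac N{2\pi a}}\int_\RR e^{-N(z-\xi)^2/2a}\,(2\cosh z)^N\sinh z\,dz .
\]
Move the contour to the horizontal line through the saddle point $z_0=\xi+a\tanh z_0$. As $\Re a<1$, the real part of the phase is uniformly strictly concave on this line when $\delta$ is small. Laplace's method gives, uniformly for $|\xi|\ge\delta$,
\[
w(h)\,e^{-Nf(h)}=\frac{\sinh z_0}{\sinh\xi}\,\big(1-a\cosh^{-2}z_0\big)^{-1/2}(1+o(1)).
\]
By the maximum principle this also holds for $|\xi|<\delta$. The logarithm of the right side is bounded.
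\end{proof}

\begin{lemma}\label{dynamic}
There is an absolute constant $C_0$ such that, if $\delta$ is small and $N$ is large, then for $(h,\beta)\in\Omega_\delta$ and every $\phi\in L^1([0,1],\CC^3)$ with $\int\phi=0$,
\[
|w(h+\phi)|\le|w(h)|\,e^{C_0N\|\phi\|_1^2}.
\]
\end{lemma}

\begin{proof}
All constants $c_i$ in this proof are absolute. We first show that if $|\Im h|$ and $\|\phi\|_1$ are at most a small constant $c_1$, then there is a constant field $h'$ with
\be\label{eff}
\tr U(h+\phi)=\tr U(h'),\qquad|h'-h|\le c_2\|\phi\|_1^2 .
\ee
Let $\lambda\in[0,1]$ and $g=h+\lambda\phi$. Let $U_s$ be the time-ordered exponential taken once around the time circle from $s$, and put $T=\tr U_s$ and $n(s)=\tr(\vec\sigma\,U_s)$. Since $\partial_sU_s=[g(s)\cdot\vec\sigma,U_s]$, the periodic function $n$ solves $\partial_sn=2i\,g\times n$. Write $n=\bar n+\tilde n$ with $\int\tilde n=0$. Then
\[
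\nabla_hT=\bar n,\qquad\partial_\lambda T=\int\phi\cdot\tilde n,
\]
and, with $\Pi$ the projection onto functions of mean zero,
\[
\big(\partial_s-2i\Re h\times\big)\tilde n=\Pi\big[-2\Im h\times\tilde n+2i\lambda\,\phi\times(\bar n+\tilde n)\big].
\]
The matrix $2i\Re h\times$ is Hermitian. For real $\gamma$, the inverse of $\partial_s-\gamma$ on functions of mean zero is, up to an additive constant, convolution with $(e^{\gamma s}-1)/(1-e^\gamma)\in[-1,0]$. So the operator on the left has an inverse that is bounded from $L^1$ to $L^\infty$, uniformly in $\Re h$. If $|\Im h|\le2c_1$, the equation therefore determines $\tilde n$ as a linear function of $\bar n$, analytic in $h$, with $\|\tilde n\|_\infty\le c_2\|\phi\|_1|\bar n|$. Hence
\[
\partial_\lambda T=q(h,\lambda)\cdot\nabla_hT,\qquad|q|\le c_2\|\phi\|_1^2 .
\]
Following the characteristic $dh/d\lambda=-q$ from $\lambda=1$ to $\lambda=0$ gives \eqref{eff}.

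By Lemma~\ref{static}, the first derivatives of $\log w$ on $\Omega_{2\delta}$ are at most $c_3N$. If $c_2\|\phi\|_1^2\le\delta$, the lemma follows from this and \eqref{eff}.

In the remaining case, let $w_0$ be the value of $w$ at $(\Re h,\Re\beta)$. Then $w_0\le|w(h)|e^{2c_3N\delta}$, and $\delta<c_2\|\phi\|_1^2$. The spectral radius of $U(h+\phi)$ is at most $e^{|\Re h|+r}$, where $r=c_2\|\phi\|_1^2$ if $\|\phi\|_1\le c_1$, and $r=\|\phi\|_1\le\|\phi\|_1^2/c_1$ otherwise. Bounding each character by the sum of the moduli of its terms gives $|w(h+\phi)|\le w_0e^{Nr}$.
\end{proof}

\subsection{The initial condition}

We will need to measure how local a map is. Let $c_0$ be a small absolute constant, to be fixed in the proof of Prop.~\ref{res}. Let $\cW_\rho$ be the set of positive functions $\om$ on $\Lambda$ with $\om_x\le e^{c_0\rho|x-y|}\om_y$ for all $x,y$, and write $\|f\|_\om=\sum_x\om_x|f_x|$. For a map $\Phi$ that carries the index $\rho$, let $[\Phi]_k$ be the least constant such that
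\[
\big\|(D^k\Phi(u)-D^k\Phi(u'))[f_1,\dots,f_k]\big\|_\om\le[\Phi]_k\,\big\|\,|u-u'|\wedge1\big\|_\om
\]
for all real $u,u'$, all $\om\in\cW_\rho$ and all $\|f_i\|_\infty\le1$. Letting $u'\to u$, we get
\be\label{slot}
\|D^{k+1}\Phi(u)[g,f_1,\dots,f_k]\|_\om\le[\Phi]_k\|g\|_\om .
\ee
The class $\cW_\rho$ shrinks as $\rho$ decreases. On $\ell^1(\om)$ with $\om\in\cW_\rho$, and also on $\ell^\infty$, the operators $\dot R_\rho$ and $A_\rho$ have norm at most $4b$.

\begin{lemma}\label{init}
If $\kappa\le\kappa_0(d)$ and $N$ is large, then $Z_1>0$ on real fields, and for every $k$,
\[
|M_1-\psi|_k+[M_1-\psi]_k\le C_k/N .
\]
For $\beta\ge\frac12$ the same holds for the derivatives in $\beta$.
\end{lemma}

\begin{proof}
Let $\partial^j_{x,s}$ be the derivative with respect to the field on the block $x$ in the direction $\delta_se_j$, where $\delta_s$ is a Dirac mass at time $s$. Dyson's expansion in the coupling $bP$ reads
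\[
Z(h)=\exp\Big(\frac b{2N}\sum_{x,y,j}P(x-y)\int_0^1\partial^j_{x,s}\partial^j_{y,s}\,ds\Big)\prod_xw(\eps_xh_x).
\]
Now $\int\partial^j_{x,s}ds=\partial_{h^j_x}$ and $R_1=bP$. So $Z_1$ is given by the same formula with $\partial^j_{x,s}$ replaced by the derivative in the direction $(\delta_s-1)e_j$, which has mean zero and total variation $2$.

Lemma~\ref{dynamic} extends to measures $\phi$ by approximation. Cauchy's formula, with radius $(Nk)^{-1/2}$ in each direction, shows that a product of $k$ such derivatives of $w$ is at most $(C_1Nk)^{k/2}|w(h_x)|$ on $\Omega_\delta$, with $C_1$ absolute.

Expand the exponential and divide by $\prod_xw(h_x)$. The result is the partition function of a gas of polymers. These are the connected sets $\cE$ of edges of $\Lambda$, loops $\{x,x\}$ being allowed, and two polymers are compatible if they share no site. Suppose that the edge $e$ is used $n_e\ge1$ times, and that $k_x$ derivatives fall on $x$. Since at most $2d+2$ half-edges meet at $x$, convexity of $t\log t$ gives $k_x^{k_x}\le\prod((2d+2)n_e)^{n_e}$, the product being over these half-edges. So the activity of $\cE$ is at most
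\[
\prod_{e\in\cE}\sum_{n\ge1}\frac{(3|b|)^n}{n!}\big(C_1(2d+2)n\big)^n\le(C_2d\kappa)^{|\cE|}
\]
for small $\kappa$, with $C_2$ absolute. For $\kappa\le\kappa_0(d)$ the criterion of Koteck\'y and Preiss \cite{KP} applies. With Lemma~\ref{static} it gives
\[
\log Z_1=N\sum_xf(h_x)+\sum_X\Phi_X(h),\qquad\sum_{X\ni x}e^{|X|}\sup|\Phi_X|\le C .
\]
Here $X$ runs over connected sets of sites. The function $\Phi_X$ depends only on $\beta$ and $(h_x)_{x\in X}$, and it is analytic when each $(h_x,\beta)$ lies in $\Omega_\delta$. On real fields $Z_1$ is real and does not vanish; it is positive by continuity from $\beta=0$. The bounds follow from Cauchy's estimates, since $\om_x\le e^{c_0|X|}\om_y$ for $x,y\in X$.
\end{proof}

The function $Z_\rho$ is the convolution of $Z_1$ with a Gaussian of covariance $(R_1-R_\rho)/N$. So $Z_\rho>0$, and $M_\rho$ is an average of values of $M_1$, whence $|M_\rho|_0\le2$. For fixed $\Lambda$ and $N$, all derivatives of $M_\rho$ are bounded, and they are Lipschitz in $\rho$ uniformly in $h$. The heat equation for $Z_\rho$ becomes
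\be\label{pol}
\partial_\rho M_\rho+DM_\rho\,\dot R_\rho M_\rho+\cL_\rho M_\rho=0,\qquad
\cL_\rho=\frac1{2N}\sum_{x,y}\dot R_\rho(x-y)\,\partial_{h_x}\cdot\partial_{h_y}.
\ee

\subsection{Bounds on derivatives}

We say that \emph{the flow is controlled at $\rho$} if, for every $s\in[\rho,1]$, the map $h\mapsto h+A_sM_s(h)$ is a diffeomorphism and
\be\label{ctrl}
|\Psi_s|_1,\ [\Psi_s]_0\le3\chi_0,\qquad|M_s|_1,\ [M_s]_0\le100\,\chi_0/s .
\ee
Here $\Psi_s$ is defined by \eqref{mf}. The inverse diffeomorphism is $u\mapsto u-A_s\Psi_s(u)$. Since $A_1=0$, we have $\Psi_1=M_1$, and the flow is controlled at $1$. The matrices $G=DM_s$ and $X=D\Psi_s$, taken at corresponding points, are symmetric and satisfy
\be\label{GX}
(1-XA_s)G=X,\qquad(1-XA_s)(1+GA_s)=1 .
\ee

\begin{lemma}\label{tame}
There is an absolute constant $n_0$ such that, if the flow is controlled at $\rho\ge\rho_\ell$, then for $k\le6$,
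\[
|\partial_\rho\Psi_\rho|_k+[\partial_\rho\Psi_\rho]_k\le CN^{-1}\rho^{d/2-n_0}.
\]
For $\beta\ge\frac12$, the bound on $|\cdot|_k$ also holds after one or two differentiations in $\beta$.
\end{lemma}

\begin{proof}
Call a quantity \emph{tame} if it is at most $C\rho^{-n}$ with $n$ absolute. The main point is that $|M_\rho|_k$ and $[M_\rho]_k$ are tame for each $k$. For $s\in[\rho,1]$, let $h_s$ solve
\[
dh_s=\dot R_sM_s(h_s)\,ds+(\dot R_s/N)^{1/2}\,dB_s,\qquad h_\rho=h,
\]
with $B$ a standard Brownian motion. Differentiate \eqref{pol} in fixed directions $f_1,\dots,f_k$ and apply It\^o's formula. This gives
\be\label{fk}
\begin{split}
D^kM_\rho(h)[f]=\EE\Big[&D^kM_1(h_1)[f]\\
&+\int_\rho^1\sum_{\emptyset\ne I\subseteq\{1,\dots,k\}}D^{k-|I|+1}M_s\big[\dot R_sD^{|I|}M_s[f_I],f_{I^c}\big](h_s)\,ds\Big].
\end{split}
\ee
For $k\ge2$, only the $k+1$ terms with $|I|\in\{1,k\}$ contain a derivative of order $k$. By \eqref{ctrl} and $b\chi_0\le\frac43$, each of them is at most $(600/s)|M_s|_k$. The other terms are tame by induction on $k$, and Gronwall's lemma shows that $|M_\rho|_k$ is tame.

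Now drive two solutions $h_s,h'_s$ by the same Brownian motion. Their difference solves an ordinary differential equation, and the bound on $[M_s]_0$ gives
\[
\big\|\,|h_s-h'_s|\wedge1\big\|_\om\le(s/\rho)^{600}\,\big\|\,|h-h'|\wedge1\big\|_\om\qquad(\om\in\cW_\rho).
\]
Subtract the two instances of \eqref{fk}, and use \eqref{slot} when the difference falls on the inner factor. For $k\ge1$ we obtain
\[
\rho^{600}[M_\rho]_k\le[M_1]_k+\int_\rho^1s^{600}\Big(\frac{1200(k+1)}s\,[M_s]_k+E_k(s)\Big)ds .
\]
Here $E_k$ is a sum of products of the quantities $|M_s|_j$ with $j\le k$ and $[M_s]_j$ with $j<k$. So $[M_\rho]_k$ is tame, again by induction and Gronwall's lemma.

Derivatives in $\beta$ are treated in the same way. Since $\dot R_\rho$ is proportional to $\beta$, the function $\partial_\beta M_\rho$ solves the linearisation of \eqref{pol} with the source $\beta^{-1}(DM_\rho\dot R_\rho M_\rho+\cL_\rho M_\rho)$, whose derivatives are tame. So $|\partial_\beta M_\rho|_k$ is tame, and then so is $|\partial_\beta^2M_\rho|_k$.

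Next, differentiate the identity $\Psi_\rho(u)=M_\rho(u-A_\rho\Psi_\rho(u))$ repeatedly. At each order the highest derivative of $\Psi_\rho$ appears with the coefficient $1+GA_\rho$. By \eqref{GX} and \eqref{ctrl}, the inverse of this matrix is bounded on $\ell^\infty$ and on $\ell^1(\om)$. By \eqref{ctrl}, the map $u\mapsto u-A_\rho\Psi_\rho(u)$ is Lipschitz for the distance $\|\,|u-u'|\wedge1\|_\om$. So Leibniz's rule and \eqref{slot} show inductively that $|\Psi_\rho|_k$, $[\Psi_\rho]_k$ and $|\partial^j_\beta\Psi_\rho|_k$ are tame.

Finally, differentiate \eqref{mf} in $\rho$ and use \eqref{pol} and \eqref{GX}. The transport term cancels, and we are left with
\be\label{dPsi}
\partial_\rho\Psi_\rho(u)=-\big(1-D\Psi_\rho(u)A_\rho\big)\,(\cL_\rho M_\rho)\big(u-A_\rho\Psi_\rho(u)\big).
\ee
The Fourier coefficients of $\dot R_\rho$ are nonnegative and their average is $\dot R_\rho(0)$. So $\cL_\rho$ is a combination of second derivatives in the bounded directions $\cos(k\cdot x)e_j$ and $\sin(k\cdot x)e_j$, with total weight at most $3\dot R_\rho(0)/N$. The lemma now follows from \eqref{diag} and \eqref{dPsi}, as only derivatives of bounded order are involved.
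\end{proof}

We take $d_0=2n_0+8$. Wherever the flow is controlled we then have
\be\label{incr2}
|\partial_\rho\Psi_\rho|_k+[\partial_\rho\Psi_\rho]_k\le C\rho^4/N\qquad(k\le6).
\ee

\subsection{Proof of Prop.~\ref{flow}}

It remains to recover \eqref{ctrl} from \eqref{incr2}, with better constants. This rests on the following bound, which we prove at the end of the section.

\begin{proposition}\label{res}
Let $N$ be large. Suppose that the flow is controlled at $\rho\ge\rho_\ell$ and that $y(\beta,\rho)\le1+\rho/2$. Let $X$ be the average of $D\Psi_\rho(u)$ over any probability distribution of real fields $u$. Then $(1-XA_\rho)^{-1}$ has norm at most $4/\rho$ on $\ell^\infty$, and at most $26/\rho$ on $\ell^1(\om)$ for each $\om\in\cW_\rho$.
\end{proposition}

Assume the hypotheses of Prop.~\ref{res}. By Lemma~\ref{init} and \eqref{incr2}, for large $N$ we have
\[
|\Psi_\rho|_1\le1.1\chi_0,\qquad[\Psi_\rho]_0\le2.1\chi_0 .
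\]
By \eqref{GX}, this gives $|M_\rho|_1\le5\chi_0/\rho$. Now let $M=M_\rho(h)$ and $M'=M_\rho(h')$. Let $X$ be the average of $D\Psi_\rho$ over the segment from $h'+A_\rho M'$ to $h'+A_\rho M$. Then \eqref{mf} gives
\[
(1-XA_\rho)(M-M')=\Psi_\rho(h+A_\rho M)-\Psi_\rho(h'+A_\rho M),
\]
and hence $[M_\rho]_0\le55\chi_0/\rho$. So all the inequalities in \eqref{ctrl} hold with room to spare.

The volume is finite, and $M_\rho$ and its derivatives are continuous in $\rho$ uniformly in $h$. So for slightly smaller $\rho$ the Jacobian $1+A_\rho DM_\rho$ still has a bounded inverse. The map $h\mapsto h+A_\rho M_\rho(h)$ is proper, so it is still a diffeomorphism, and \eqref{ctrl} persists. Being controlled is also a closed condition. At $\rho=1$ we have $y\le\frac43+O(N^{-1})<\frac32$. The flow is therefore controlled until $y(\beta,\rho)=1+\rho/2$ or $\rho=\rho_\ell$, and this defines $\rho_*$. The bounds \eqref{incr} follow from Lemmas~\ref{init} and~\ref{tame}. \qed

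\medskip

The idea of Prop.~\ref{res} is that a field can only lower the susceptibility of a block, by \eqref{v}. This acts as a killing term for a random walk. The corrections to $D\psi$ have no definite sign, but they vanish to second order at zero field, so the killing absorbs them after a local averaging. We need a lemma on convolution kernels. Write $P_t=e^{-t(1-P)}$.

\begin{lemma}\label{deconv}
Let $K$ be a kernel on $\ZZ^d$ or on $\Lambda$ that is invariant under reflections and permutations of the coordinates. Then $K=\sum_xK(x)+(1-P)K'$, where
\[
\|K'\|_1\le C\sum_x|K(x)|(1+|x|)^4 .
\]
\end{lemma}

\begin{proof}
A kernel on $\Lambda$ can be lifted to $\ZZ^d$ by dividing each value equally among the shortest representatives, so we may work on $\ZZ^d$. Let $L$ be the sum in the bound. By symmetry there is $\gamma$ with $|\gamma|\le CL$ such that $K-\sum_xK(x)-\gamma(1-P)$ has vanishing moments up to order three. By the discrete Taylor formula this kernel equals $\sum_{|\alpha|=4}\nabla^\alpha g_\alpha$, with $\|g_\alpha\|_1\le CL$. Finally $\nabla^\alpha=(1-P)\int_0^\infty\nabla^\alpha P_t\,dt$, and $\|\nabla^\alpha P_t\|_1\le C(1+t)^{-2}$.
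\end{proof}

\begin{proof}[Proof of Prop.~\ref{res}]
Write $A=A_\rho$. Operator norms are on $\ell^\infty$ unless we say otherwise. We decompose
\[
\Psi_\rho=\psi+\int_{[\rho,1]}\Delta_s\,\nu(ds),
\]
where $\nu$ is Lebesgue measure plus a unit mass at $1$, $\Delta_1=\Psi_1-\psi$, and $\Delta_s=-\partial_s\Psi_s$ for $s<1$. Each $\Delta_s$ is odd, and $|\Delta_s|_k+[\Delta_s]_k\le Cs^4/N$. Taking $\om=e^{c_0s|\,\cdot\,-y|}$ in \eqref{slot} gives
\be\label{loc}
\sum_x|D\Delta_s(u)_{xy}|\,e^{c_0s|x-y|}\le Cs^4/N .
\ee
Let $X_0=D\Psi_\rho(0)$. By symmetry it is a scalar convolution kernel. Its total mass is $\lambda=y/b=\chi_0+O(N^{-1})$. With a bar denoting the average over $u$, we have
\[
X=X_0-\chi_0V+\int Y_s\,\nu(ds),\qquad
V=1-\overline{D\psi(u)}/\chi_0,\qquad
Y_s=\overline{D\Delta_s(u)}-D\Delta_s(0).
\]
The matrix $V$ is block diagonal. With $v_x=\overline{v(u_x)}$, the inequalities \eqref{v} give $\|1-V_x\|\le1-v_x$ and $\|V_x\|\le13v_x$.

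\emph{The killed walk.}
Let $\mu=1-(1-\rho)y$. Then $\rho/2\le\mu\le1$. Define
\[
\cG=\big(1-(1-\mu)(1-V)P\big)^{-1},\qquad\bar\cG=\big(1-(1-\mu)(1-v)P\big)^{-1}.
\]
The Neumann series show that $|\cG g|\le\bar\cG|g|$ pointwise. Applying $\bar\cG^{-1}$ to the constant function $1$ gives $\mu+(1-\mu)v\ge\max(\mu,v)$. Hence $\bar\cG1\le1/\mu$ and $\bar\cG v\le1$. Since $1-P=\cG^{-1}-\mu P-(1-\mu)VP$, and likewise for $\bar\cG$, we obtain
\be\label{killed}
\|\cG\|\le2/\rho,\qquad\|\cG V\|\le13,\qquad\|\cG(1-P)\|\le15,\qquad\|\bar\cG(1-P)\|\le3 .
\ee

\emph{The translation invariant part.}
We have $P-Q_k=(1-P)\int_0^{\tau_k}PP_t\,dt$ and $2^{-k}\tau_k\le\theta$. So
\[
A=b(1-\rho)P+(1-P)B,\qquad\|B\|\le b\theta .
\]
By \eqref{loc} and Lemma~\ref{deconv}, $X_0=\lambda+(1-P)K'$ with $\|K'\|\le C/N$. As $\lambda b(1-\rho)=1-\mu$, these identities give
\be\label{split}
1-XA=\cG^{-1}-(1-P)(\lambda B+K'A)+V\big(\chi_0A-(1-\mu)P\big)-\int Y_sA\,\nu(ds),
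\ee
and $\|\chi_0A-(1-\mu)P\|\le2\chi_0b\theta+C/N$. By \eqref{killed}, the product of $\cG$ with the second and third terms on the right of \eqref{split} has norm at most $58\theta+C/N$.

\emph{The field-dependent part.}
We claim that $\|\cG Y_s\|\le C/N$. Fix $f$ with $\|f\|_\infty\le1$. We first show that
\be\label{quad}
\|Y_sf\|_\om\le CN^{-1}s^4\,\|v\|_\om\qquad(\om\in\cW_s).
\ee
Given $u$, let $\tilde u_x=u_x$ if $|u_x|\le1$ and $\tilde u_x=0$ otherwise. Replacing $u$ by $\tilde u$ changes $D\Delta_s(u)f$ by at most $[\Delta_s]_1\|\mathbf 1_{|u|>1}\|_\om$. Now join $0$ to $\tilde u$ by the path
\[
u^t_x=\tilde u_x\min(1,t/|\tilde u_x|),\qquad0\le t\le1 .
\]
Then $\|u^t\|_\infty\le t$ and $|\partial_tu^t_x|=\mathbf 1_{|\tilde u_x|>t}$. Since $\Delta_s$ is odd, $D^2\Delta_s(0)=0$. So \eqref{slot}, applied to the third derivative, gives
\[
\big\|D^2\Delta_s(u^t)[\partial_tu^t,f]\big\|_\om\le[\Delta_s]_2\,t\,\|\mathbf 1_{|\tilde u|>t}\|_\om .
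\]
The integral over $t$ is at most $[\Delta_s]_2\|\,|\tilde u|^2\|_\om$. The last inequality in \eqref{v}, averaged over $u$, now gives \eqref{quad}.

Let $T=(c_0s)^{-2}$, and let $\om^T$ be the periodisation of $T^{-d/2}e^{-|x|/\sqrt T}$. Its translates belong to $\cW_s$, and the standard heat kernel bound gives $P_T\le C\om^T$. So \eqref{quad} implies the pointwise bound
\[
|P_TY_sf|\le CN^{-1}s^4\,\om^T*v .
\]
By Lemma~\ref{deconv}, $\om^T=\gamma+(1-P)K''$ with $\gamma\le C$ and $\|K''\|_1\le CT^2$. Hence $\bar\cG(\om^T*v)\le C+CT^2$, by \eqref{killed} and $\bar\cG v\le1$. Also $\|\cG(1-P_T)\|\le15T$ and $\|Y_s\|\le Cs^4/N$. Altogether
\[
\|\cG Y_sf\|_\infty\le\|\cG(1-P_T)Y_sf\|_\infty+\|\cG P_TY_sf\|_\infty\le CN^{-1}s^4T^2\le C/N,
\]
as claimed.

Thus \eqref{split} gives $\|\cG(1-XA)-1\|\le58\theta+C/N\le\frac12$, and so $\|(1-XA)^{-1}\|\le4/\rho$.

\emph{Weights.}
Since $X$ and $A$ are symmetric, the norm of $(1-XA)^{-1}$ on $\ell^1$ is the norm on $\ell^\infty$ of
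\[
(1-AX)^{-1}=1+A(1-XA)^{-1}X .
\]
As $\|A\|\le2b$ and $\|X\|\le1.1\chi_0$, this is at most $13/\rho$. We conclude by the method of Combes and Thomas \cite{CT}. Let $\om\in\cW_\rho$ and $r=c_0\rho$. We have $\sum_xQ_k(x)e^{r|x|}\le\exp(r+\tau_k(e^r-1))$, and $\rho\tau_k\le2\theta$ for the two indices $k$ that occur in $R_\rho$. So conjugation by $\om$ changes $A$ by at most an absolute constant times $br$, in norm on $\ell^1$. It does not change $D\psi$, and by \eqref{loc} it changes $D\Delta_s$ by at most $C\rho s^3/N$. If $c_0$ is a small enough absolute constant and $N$ is large, it therefore changes $XA$ by at most $\rho/26$. This gives the bound $26/\rho$ on $\ell^1(\om)$.
\end{proof}

\subsection{Proof of Prop.~\ref{order}}\label{sec order}

Let $(\cdot\,,\cdot)$ denote the Duhamel two-point function at zero field, and put
\[
\hat g(k)=\frac1{N^2}\sum_xe^{ik\cdot x}\,\frac{\partial_{h_0}\cdot\partial_{h_x}Z(0)}{Z(0)}
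=\frac1{N^2}\sum_xe^{ik\cdot x}\,\eps_x\sum_j\big(S^{(j)}_0,S^{(j)}_x\big).
\]
The hamiltonian \eqref{model} is that of a nearest-neighbour antiferromagnet, with coupling $\kappa/2dN$, plus the single-site terms $\vec S_x^{\,2}$. These are real matrices that commute with rotations, so they do not affect reflection positivity. The infrared bound of \cite{DLS} gives
\be\label{IR}
\hat g(k)\le\frac C{N\beta\,(1-\hat P(k))}\qquad(k\ne0).
\ee
The Duhamel function is dominated by the equal-time one, so $\hat g(0)\le3|\Lambda|\sigma_\Lambda^2$.

First let $\beta\le\beta_0$, and write $\rho=\rho_*$, so that $y=1+\rho/2$. We estimate
\[
\mathcal D=\frac1{|\Lambda|}\Big(\frac1N\log Z(0)-F_\rho(0)\Big)
\]
from both sides, using \eqref{undo}. The Hessian of $F_\rho$ is symmetric, so it has norm at most $C/\rho$ on $\ell^2$ as well as on $\ell^\infty$.

For the lower bound, write $M_\rho(he_3)=m_\rho(h)e_3$. Expanding \eqref{mf}, and using $|m_\rho(h)|\le Ch/\rho$, we find
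\[
m_\rho(h)=\frac{y\,h}{b\,(1-(1-\rho)y)}+O\Big(\frac{h^3}{\rho^4}\Big)=\frac{2+\rho}{1+\rho}\,\frac h{b\rho}+O\Big(\frac{h^3}{\rho^4}\Big).
\]
So $m_\rho(h)\ge1.4\,h/(b\rho)$ for $0\le h\le h_0:=c\rho^{3/2}$. Shifting $\zeta$ by $h_0e_3$ costs a relative entropy $N|\Lambda|h_0^2/(2b\rho)$. Jensen's inequality and \eqref{diag} give
\be\label{lower}
\mathcal D\ge\int_0^{h_0}m_\rho(h)\,dh-\frac{h_0^2}{2b\rho}-\frac C\rho\,\frac{R_\rho(0)}N\ge c\rho^2-\frac{C\rho^{d/2}}N .
\ee

For the upper bound, let $\EE_*$ be the expectation under the law of $\zeta$ weighted by $Z_\rho(\zeta)$. Relative entropy is nonnegative and $\nabla F_\rho(0)=0$, so
\[
|\Lambda|\,\mathcal D\le\EE_*\big[F_\rho(\zeta)-F_\rho(0)\big]\le\frac C\rho\,\EE_*\|\zeta\|_2^2 .
\]
Two Gaussian integrations by parts in \eqref{undo} give
\[
\frac1{|\Lambda|}\EE_*\|\zeta\|_2^2=\frac{3R_\rho(0)}N+\frac1{|\Lambda|}\sum_k\hat R_\rho(k)^2\,\hat g(k).
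\]
We have $\hat R_\rho(k)\le C\rho\,e^{-c(1-\hat P(k))/\rho}$. So by \eqref{IR} the terms with $k\ne0$ contribute at most $C\rho^{1+d/2}/N$ for large $\ell$. Hence
\[
\mathcal D\le C\rho\,\sigma_\Lambda^2+C\rho^{d/2}/N .
\]
Comparing with \eqref{lower}, we get $\sigma_\Lambda^2\ge c\rho$ when $N$ is large.

Now let $\beta\ge\beta_0$. The variational principle, applied to product states, gives
\[
\frac{\log Z(0)}{N|\Lambda|}-\log2\ge\max_{z}\Big(\log\cosh z-\frac{z^2}{2\beta}\Big)\ge c\beta .
\]
By convexity in $\beta$, the left side is at most $\beta\langle-H\rangle/(N|\Lambda|)$, and this is at most $\beta\langle\vec S_0^{\,2}\rangle/2N^2$. So $\langle\vec S_0^{\,2}\rangle/N^2\ge c$. Let $\hat g_{\rm eq}$ be defined like $\hat g$, with equal-time correlations. In this normalisation the double commutator of a Fourier mode with $\beta H$ is at most $C\beta/N$. The Falk--Bruch inequality (see \cite{DLS}) and \eqref{IR} give
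\[
\hat g_{\rm eq}(k)\le\hat g(k)+C\sqrt{\hat g(k)\,\beta/N}\le\frac C{N(1-\hat P(k))}\qquad(k\ne0).
\]
The average of $\hat g_{\rm eq}$ over $k$ is $\langle\vec S_0^{\,2}\rangle/N^2$, and $\hat g_{\rm eq}(0)=3|\Lambda|\sigma_\Lambda^2$. Therefore $3\sigma_\Lambda^2\ge c-C/N$, which completes the proof. \qed

\begin{thebibliography}{99}
\small

\bibitem{Aiz} M.~Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models}, Comm. Math. Phys. 86 (1982).

\bibitem{ABF} M.~Aizenman, D.~J.~Barsky, R.~Fern\'andez, \emph{The phase transition in a general class of Ising-type models is sharp}, J. Stat. Phys. 47 (1987).

\bibitem{AF} M.~Aizenman, R.~Fern\'andez, \emph{On the critical behavior of the magnetization in high-dimensional Ising models}, J. Stat. Phys. 44 (1986).

\bibitem{AN} M.~Aizenman, B.~Nachtergaele, \emph{Geometric aspects of quantum spin states}, Comm. Math. Phys. 164 (1994).

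\bibitem{Ang} O.~Angel, \emph{Random infinite permutations and the cyclic time random walk}, Discrete Math. Theor. Comput. Sci. Proc. AC (2003).

\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau, B.~Dagallier, \emph{Stochastic dynamics and the Polchinski equation: an introduction}, Probab. Surv. 21 (2024).

\bibitem{BBS} R.~Bauerschmidt, D.~C.~Brydges, G.~Slade, \emph{Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model}, J. Stat. Phys. 157 (2014).

\bibitem{BD} R.~Bauerschmidt, B.~Dagallier, \emph{Log-Sobolev inequality for near critical Ising models}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{BEL} V.~Betz, J.~Ehlert, B.~Lees, \emph{Phase transition for loop representations of quantum spin systems on trees}, J. Math. Phys. 59 (2018).

\bibitem{BELR} V.~Betz, J.~Ehlert, B.~Lees, L.~Roth, \emph{Sharp phase transition for random loop models on trees}, arXiv:1812.03937.

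\bibitem{Bjo} J.~E.~Bj\"ornberg, \emph{Infrared bound and mean-field behaviour in the quantum Ising model}, Comm. Math. Phys. 323 (2013).

\bibitem{BU1} J.~E.~Bj\"ornberg, D.~Ueltschi, \emph{Critical parameter of random loop model on trees}, arXiv:1608.08473.

\bibitem{BU} J.~E.~Bj\"ornberg, D.~Ueltschi, \emph{Critical temperature of Heisenberg models on regular trees, via random loops}, arXiv:1803.11430.

\bibitem{BK} D.~C.~Brydges, T.~Kennedy, \emph{Mayer expansions and the Hamilton--Jacobi equation}, J. Stat. Phys. 48 (1987).

\bibitem{CT} J.~M.~Combes, L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem{DSS} J.~Ding, J.~Song, R.~Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields 186 (2023).

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis, G.~Slade, \emph{A random walk approach to high-dimensional critical phenomena}, arXiv:2605.21438.

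\bibitem{DLS} F.~J.~Dyson, E.~H.~Lieb, B.~Simon, \emph{Phase transitions in quantum spin systems with isotropic and nonisotropic interactions}, J. Stat. Phys. 18 (1978).

\bibitem{ES} D.~Elboim, A.~Sly, \emph{Infinite cycles in the interchange process in five dimensions}, arXiv:2211.17023.

\bibitem{FH} R.~P.~Feynman, A.~R.~Hibbs, \emph{Quantum Mechanics and Path Integrals}, McGraw-Hill (1965).

\bibitem{Ham} A.~Hammond, \emph{Sharp phase transition in the random stirring model on trees}, Probab. Theory Related Fields 161 (2015).

\bibitem{HH} A.~Hammond, M.~Hegde, \emph{Critical point for infinite cycles in a random loop model on trees}, Ann. Appl. Probab. 29 (2019).

\bibitem{KT} T.~Koma, H.~Tasaki, \emph{Symmetry breaking in Heisenberg antiferromagnets}, Comm. Math. Phys. 158 (1993).

\bibitem{KP} R.~Koteck\'y, D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986).

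\bibitem{OAI} OpenAI, \emph{Spontaneous magnetization in the quantum Heisenberg ferromagnet}, preprint, github.com/openai/math (2026).

\bibitem{Pen} O.~Penrose, \emph{Bose--Einstein condensation in an exactly soluble system of interacting particles}, J. Stat. Phys. 63 (1991).

\bibitem{Pol} J.~Polchinski, \emph{Renormalization and effective lagrangians}, Nuclear Phys. B 231 (1984).

\bibitem{SG} B.~Simon, R.~B.~Griffiths, \emph{The $(\varphi^4)_2$ field theory as a classical Ising model}, Comm. Math. Phys. 33 (1973).

\bibitem{Toth90} B.~T\'oth, \emph{Phase transition in an interacting Bose system. An application of the theory of Ventsel' and Freidlin}, J. Stat. Phys. 61 (1990).

\bibitem{Toth} B.~T\'oth, \emph{Improved lower bound on the thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet}, Lett. Math. Phys. 28 (1993).

\bibitem{Uel} D.~Ueltschi, \emph{Random loop representations for quantum spin systems}, J. Math. Phys. 54 (2013).

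\bibitem{Wet} C.~Wetterich, \emph{Exact evolution equation for the effective potential}, Phys. Lett. B 301 (1993).

\end{thebibliography}

\end{document}
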